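\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\title{Degrees of curves, and the integral Hodge conjecture for ball quotients and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the integral Hodge conjecture fails on many Shimura varieties of large level. Among them are the Siegel modular varieties of genus at least three, and compact ball quotients of every dimension at least three. The reason is a congruence: up to a bounded factor, the degree of every $d$-dimensional subvariety at level $N$ is divisible by $N^{d}$, while there are integral homology classes whose degree is nonzero and independent of $N$.
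\end{abstract}

\section{Introduction and Preliminaries}\label{intro}

The integral Hodge conjecture concerns the homology classes that can be built out of subvarieties. Let $Y$ be a smooth complex projective variety of dimension $n$. Write $\mathrm{Hdg}_{d}(Y)$ for the group of classes in $H_{2d}(Y;\Z)/\text{torsion}$ whose Poincar\'e dual has type $(n-d,n-d)$, and $\mathrm{Alg}_{d}(Y)$ for the subgroup generated by the subvarieties of dimension $d$. The conjecture predicts the vanishing of
\[
\Delta_{d}(Y)=\mathrm{Hdg}_{d}(Y)/\mathrm{Alg}_{d}(Y).
\]
It is false in general. The first counterexamples \cite{AH} were torsion classes. Koll\'ar \cite{Kollar} then found hypersurfaces with $\Delta_{1}\neq 0$, by degenerating them and showing that the degrees of all their curves have a common factor. Hassett--Tschinkel and Totaro obtained examples over number fields by reduction modulo a prime, see \cite{Totaro}. More recent counterexamples include threefolds of Kodaira dimension zero \cite{BO} and abelian varieties \cite{EGS}. These degeneration arguments select a suitable member of a family. An irreducible locally symmetric variety of dimension at least two is rigid, so that no such choice is available.

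The degrees of curves on locally symmetric varieties have mostly been studied through inequalities. Hwang and To \cite{HT} bound them from below on compact ball quotients in terms of the injectivity radius, and Brunebarbe \cite{Brunebarbe} shows that all subvarieties become more hyperbolic as the level grows. Di Cerbo \cite{DiCerbo} reads the canonical degree of a curve on a ball quotient as a Toledo invariant. From Toledo's inequality \cite{Toledo} he obtains the Seshadri constants of fake projective planes, and he points out how little is known about which degrees actually occur. In this paper we find an arithmetic restriction on the degrees, in the following setting.

\begin{defn}\label{tower}
Let $(G,\D)$ be a Shimura datum with $G^{\mathrm{ad}}$ simple over $\Q$, embedded in the Siegel datum of $\GSp_{2g}$. Let $\D^{+}$ be a component of $\D$ lying in the Siegel upper half space, and let $G(\Q)_{+}$ be its stabilizer. The associated \emph{congruence tower} is the family of varieties
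\[
X(N)=\Gamma(N)\backslash\D^{+},\qquad \Gamma(N)=G(\Q)_{+}\cap\ker\big(\Sp_{2g}(\Z)\to\Sp_{2g}(\Z/N)\big),
\]
for $N\geq 3$. Its dimension and rank are those of the symmetric space $\D^{+}$.
\end{defn}

Degrees are measured with the Hodge line bundle $\lam$. We prove that every subvariety $Z$ of dimension $d$ of the Satake compactification of the Siegel modular variety of level $N$ satisfies
\[
\lam^{d}\cdot Z\equiv 0 \pmod{N^{d}},
\]
as soon as $N$ is odd and not a prime power. For the other levels this holds up to a bounded factor, see Theorem \ref{divisible}. On the other hand, in any congruence tower of dimension at least two, each $H_{2}(X(N);\Z)$ contains a class of one fixed nonzero degree, see Theorem \ref{bounded}. If the second homology consists of Hodge classes, the integral Hodge conjecture must then fail for large $N$, and the order of $\Delta_{1}$ grows at least linearly with $N$.

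This happens in \emph{every} congruence tower of rank at least three, for example for Hilbert modular threefolds. It also happens for compact ball quotients of every dimension $n\geq 3$, where the conjecture fails for cycles of all dimensions $1\leq d<n/2$. The precise statement is Theorem \ref{main} in Section \ref{final}. As a concrete case, the Siegel modular variety of genus $3$ and level $15$ has an integral Hodge class of degree $2$, but all its curves have degree divisible by $15$. To our knowledge, these are the first counterexamples among Shimura varieties. The method does not decide the conjecture for curves when $h^{2,0}\neq 0$, and it does not reach Shimura varieties that are not of abelian type.

Both theorems have antecedents. The congruence comes from the inseparability of level $p^{k}$ structures modulo $p$. This is classical for modular curves \cite{KM}, and on the ordinary locus it follows from Serre--Tate theory. Farb, Kisin and Wolfson \cite{FKW} use the latter to compute the essential dimension of congruence covers, and the same phenomenon underlies Scholze's perfectoid Shimura varieties \cite{Scholze}. We need it for arbitrary subvarieties, whose reduction may miss the ordinary locus or lie in the boundary. For groups with the congruence subgroup property, bounds like the one in Theorem \ref{bounded} go back to Deligne \cite{Deligne78}. For ball quotients, Hill \cite{Hill} states such a bound in a remark for congruence lattices of the second type, and expects one for the first type on computational grounds. No bound holds if non-congruence covers are allowed, see \cite{Hill} and \cite{ST}.

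Sections \ref{Siegel} and \ref{balls} collect the facts we use about Siegel modular varieties and ball quotients. Section \ref{local} proves the local inseparability statement, and Section \ref{degrees} derives the congruence from it. In Section \ref{small} we produce homology classes of small degree by reducing modulo a second prime. Section \ref{final} contains the main theorem, followed by consequences for Toledo invariants and Seshadri constants.

\subsection{Siegel Modular Varieties}\label{Siegel}

For $N\geq 3$, let $\A_{g}(N)$ be the fine moduli scheme of principally polarized abelian varieties of dimension $g$ with a symplectic level $N$ structure. It is smooth over $\Z[\zeta_{N},1/N]$, and $\lam$ denotes the determinant of its Hodge bundle. The following facts can be found in \cite[Chapters II--IV and Theorem V.2.5]{FC}; see also \cite[Expos\'e IX]{SGA7} and \cite[Theorem 7.2.4.1]{Lan}.

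\begin{itemize}
\item[(S1)] Let $A$ be the abelian scheme given by a point of $\A_{g}(N)$ with values in a local ring. The Kodaira--Spencer map identifies the relative tangent module at this point with the symmetric tensors in $H^{1}(A,T_{A})=\Lie A\otimes H^{1}(A,\OO_{A})$. These form a direct summand.

\item[(S2)] The Satake compactification $\A^{*}_{g}(N)$ is projective over $\Z[\zeta_{N},1/N]$, and $\lam$ extends to an ample line bundle on it. It is stratified by copies of $\A_{h}(N)$ with $0\leq h\leq g$. Over $\C$, the closure of such a stratum is the image of a finite birational map from $\A^{*}_{h}(N)$. These maps, and the finite maps that lower the level, are compatible with $\lam$.

\item[(S3)] Let $M\geq 3$, and let $R$ be a complete discrete valuation ring over $\Z[\zeta_{M},1/M]$, with fraction field $F$ of characteristic zero and residue field $\kappa$. The abelian variety $A$ attached to a point $x\in\A_{g}(M)(F)$ has semistable reduction. The abelian part of its Raynaud extension is a principally polarized abelian scheme $B$ over $R$, of some dimension $h$. For all $m$, the Galois module $B[m](\overline F)$ is a subquotient of $A[m](\overline F)$. The specialization of $x$ in $\A^{*}_{g}(M)(\kappa)$ lies in a stratum $\A_{h}(M)$, and over $\overline\kappa$ its underlying polarized abelian variety is $B_{\overline\kappa}$.
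\end{itemize}

In a congruence tower, each $X(N)$ is a smooth quasi-projective variety with a finite map to $\A_{g}(N)_{\C}$. We denote by $\overline X(N)$ any smooth projective compactification to which the map to $\A^{*}_{g}(N)_{\C}$ extends, and we keep the notation $\lam$ for all pull-backs of $\lam$.

\subsection{Ball Quotients and the Toledo Invariant}\label{balls}

Every arithmetic lattice in $\mathrm{PU}(n,1)$, and more generally every irreducible arithmetic lattice of abelian type, is commensurable with the groups of some congruence tower \cite[\S 2.3]{Deligne79}. Let $X$ be a compact ball quotient of dimension $n$, and let $\omega$ be its K\"ahler form of holomorphic sectional curvature $-1$. A map $f:\Sigma\to X$ from a closed oriented surface has Toledo invariant
\[
T(f)=\frac{1}{2\pi}\int_{\Sigma}f^{*}\omega=\frac{2}{n+1}\,K_{X}\cdot f_{*}[\Sigma].
\]
In a congruence tower of compact ball quotients, $c_{1}(\lam)$ is represented by an invariant K\"ahler form. Hence $c_{1}(K_{X(N)})=\nu\, c_{1}(\lam)$ in rational cohomology, where $\nu\in\Q_{>0}$ does not depend on $N$.

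We say that a tower of ball quotients of dimension $n\geq 2$ is of the \emph{second type} if $G^{\mathrm{der}}$ is the special unitary group of a division algebra $D$ of degree $n+1$ over a CM field, with an involution of the second kind. The varieties $X(N)$ are then compact, and the $\Gamma(N)$ are congruence subgroups of $G^{\mathrm{der}}(\Q)$. Fake projective planes, and the fake projective $4$-spaces of \cite{PY}, are commensurable with such towers. We use the following results.

\begin{itemize}
\item[(B1)] If the tower is of the second type and $n+1$ is prime, then $H^{2d}(X(N);\Q)$ has dimension one for $2d<n$. This is due to Clozel \cite[Theorem 3.4]{Clozel}.

\item[(B2)] For every $n\geq 3$ there are a tower of the second type of dimension $n$, and a prime $q_{0}$, such that the same conclusion holds for all $N$ prime to $q_{0}$.

\item[(B3)] In a tower of the second type with $n=2$, every $X(N)$ has Picard number one. This is due to Blasius and Rogawski \cite[Theorem 3]{BR}.
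\end{itemize}

To obtain (B2), take an imaginary quadratic field in which $q_{0}$ splits. Let $D$ have invariants $1/(n+1)$ and $-1/(n+1)$ at the places over $q_{0}$ and be split elsewhere, and equip it with an involution of signature $(n,1)$. Let $G$ be the group of unitary similitudes. Over $\Q_{q_{0}}$ its symplectic representation is the sum of two dual $G$-stable Lagrangians, so we can choose a self-dual lattice stable under the maximal compact subgroup of $G(\Q_{q_{0}})$. For $N$ prime to $q_{0}$ the level at $q_{0}$ is then maximal. If moreover $N$ is sufficiently divisible, $X(N)$ is $q_{0}$-adically a quotient of Drinfeld's symmetric space \cite[Theorem 6.50]{RZ}. Such a quotient has the Betti numbers of $\mathbb P^{n}$ outside the middle degree \cite[\S 5]{SS}. The remaining $N$ prime to $q_{0}$ follow, because rational cohomology injects into that of a finite cover.

\section{Level structures and inseparability}\label{local}

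Fix a prime $p$ and an integer $k\geq 1$. In this section we show that a family of abelian varieties with rational $p^{k}$-torsion is, modulo $p$, a pull-back by a power of Frobenius. The first step is to prove that its Kodaira--Spencer class is nearly divisible by $p^{k}$. This is a form of the estimate of Faltings and Fargues for the cokernel of the Hodge--Tate map, see \cite{Fargues}. We give a direct proof, valid for all $p$.

Let $V$ be the ring of integers of a complete algebraically closed valued extension of $\Q_{p}$, with real valuation $v$ normalized by $v(p)=1$. If $H=\Spec\Lambda$ is a finite locally free commutative group scheme over $V$, we regard $\Lambda$ as a lattice in the space $\Lambda[1/p]$ of all functions $H(V)\to V[1/p]$.

\begin{lem}\label{cocycle}
Let $\theta:H(V)\to V$ be a function such that
\[
\delta\theta(x,y)=\theta(x)+\theta(y)-\theta(x+y)
\]
lies in $\Lambda\otimes\Lambda$. Then $a\theta\in\Lambda$ for every $a\in V$ with $v(a)>1/(p-1)$.
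\end{lem}

\begin{proof}
Let $t\in V$. The series $\exp(ta\,\delta\theta)$ converges to a unit of $\Lambda\otimes\Lambda$. This unit is a symmetric $2$-cocycle, so it defines a commutative extension of $H$ by $\G_{m}$. The splittings of such an extension form a torsor under the Cartier dual $H^{\vee}$, see \cite[VIII.3.3.1]{SGA7}. The torsor is finite and flat over $V$, and $V[1/p]$ is algebraically closed, so it has a $V$-point. Thus there is $w\in\Lambda^{\times}$ with
\[
w(x+y)=w(x)\,w(y)\exp\big(ta\,\delta\theta(x,y)\big).
\]
It follows that $w\cdot\exp(ta\theta)$ is a character of the finite group $H(V)$. Every such character belongs to $\Lambda^{\times}$, because $H^{\vee}(V[1/p])=H^{\vee}(V)$. Hence $\exp(ta\theta)\in\Lambda$ for all $t\in V$.

Expand $\exp(ta\theta)$ in a basis of $\Lambda$. Each coordinate is a power series in $t$ which converges on $V$ and maps $V$ to $V$. Since the residue field of $V$ is infinite, such a series has all its coefficients in $V$. Taking the coefficient of $t$ gives $a\theta\in\Lambda$.
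\end{proof}

\begin{lem}\label{KS}
Let $A$ be an abelian scheme over $V$, and let $A'$ be a deformation of $A$ over $V[\varepsilon]/(\varepsilon^{2})$, with class $\xi\in H^{1}(A,T_{A})$. Assume that every $p^{k}$-torsion section of $A$ lifts to a $p^{k}$-torsion section of $A'$. Then $a\xi\in p^{k}H^{1}(A,T_{A})$ for every $a\in V$ with $v(a)>1/(p-1)$.
\end{lem}

\begin{proof}
The Weil restriction of $A'$ to $V$ is a commutative extension of $A$ by the vector group $\Lie A$. Its sections over an open set of $A$ are the trivializations of the deformation over that set. So its class as a torsor is $\xi$, up to sign. Push it out along a linear form on $\Lie A$. We get an extension
\[
0\to\G_{a}\to E\to A\to 0,
\]
whose class $\eta\in H^{1}(A,\OO_{A})$ is the corresponding coordinate of $\xi$. It suffices to show that $a\eta$ is divisible by $p^{k}$.

Let $H=A[p^{k}]=\Spec\Lambda$. By assumption, each $x\in H(V)$ has a $p^{k}$-torsion lift $\tau(x)\in E(V)$. This lift is unique since $V$ is torsion free, and so $\tau$ is a homomorphism. As $H$ is affine, there is also a morphism of schemes $\sigma:H\to E$ lifting the inclusion of $H$ in $A$. Set $\theta=\sigma-\tau:H(V)\to V$. Then
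\[
\delta\theta(x,y)=\sigma(x)+\sigma(y)-\sigma(x+y)
\]
is a morphism $H\times H\to\G_{a}$. By Lemma \ref{cocycle}, $a\theta$ is a morphism $H\to\G_{a}$.

Let $\iota:E\to E_{a}$ be the push-out along multiplication by $a$ on $\G_{a}$. The morphism $\iota\sigma-a\theta:H\to E_{a}$ lifts the inclusion of $H$, and it agrees with $\iota\tau$ on $V$-points. By flatness it is a homomorphism. The quotient $E_{a}/H$ is then an extension of $A/H\cong A$ by $\G_{a}$, and $E_{a}$ is its pull-back under $[p^{k}]:A\to A$. The class of $E_{a}$ is $a\eta$, and $[p^{k}]^{*}$ acts on $H^{1}(A,\OO_{A})$ as multiplication by $p^{k}$. This proves the lemma.
\end{proof}

Now let $O$ be a complete discrete valuation ring of characteristic zero, with uniformizer $\pi$ and residue field $\overline{\F}_{p}$. Let $R\supset O$ be a complete discrete valuation ring with the \emph{same} uniformizer, whose residue field $\kappa$ is finitely generated of transcendence degree $d$ over $\overline{\F}_{p}$. Put
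\[
q=p^{k}\ \text{ if $p$ is odd},\qquad q=2^{k-1}\ \text{ if $p=2$}.
\]

\begin{prop}\label{key}
Let $M\geq 3$ be prime to $p$, and let $x\in\A_{h}(M)(R)$. Assume that all $p^{k}$-torsion points of the generic fiber of the corresponding abelian scheme $B$ are rational. Then the reduction $\bar x\in\A_{h}(M)(\kappa)$ is defined over the subfield $\kappa^{q}$ of $q$-th powers.
\end{prop}

\begin{proof}
Let $t_{1},\dots,t_{d}\in R$ lift a separating transcendence basis of $\kappa$. For every $m$, the ring $R/\pi^{m}$ is \'etale over $O[t_{1},\dots,t_{d}]_{(\pi)}/\pi^{m}$. So there is a unique homomorphism of $O$-algebras
\[
\Phi:R\to R[[u_{1},\dots,u_{d}]],\qquad \Phi(f)=\sum_{\alpha}\partial^{[\alpha]}(f)\,u^{\alpha},
\]
with $\partial^{[0]}=\mathrm{id}$ and $\Phi(t_{i})=t_{i}+u_{i}$. The coefficient of $u_{i}$ is a derivation $\partial_{i}$ of $R$. The two derivations $\Phi\circ\partial_{i}$ and $(\partial/\partial u_{i})\circ\Phi$ agree on the $t_{j}$, so they are equal. With $e_{i}$ the $i$-th unit vector, this reads
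\begin{equation}\label{hasse}
\alpha_{i}\,\partial^{[\alpha]}=\partial^{[\alpha-e_{i}]}\circ\partial_{i}\qquad(\alpha_{i}\geq 1).
\end{equation}

The point $x$ factors through an affine open set of $\A_{h}(M)_{O}$. Let $f\in R$ be the pull-back of a regular function on this set. We must show that $\bar f\in\kappa^{q}$.

Let $V$ be the ring of integers of the completed algebraic closure of $R[1/p]$. The homomorphism $R\to V[\varepsilon]/(\varepsilon^{2})$, $r\mapsto r+\varepsilon\partial_{i}r$, defines a tangent vector to $\A_{h}(M)$ at the $V$-point $x$, and with it a deformation of $B_{V}$. Every $p^{k}$-torsion section of $B_{V}$ comes from $B(R)$, and so it lifts to a $p^{k}$-torsion section of this deformation. By Lemma \ref{KS} and (S1), the tangent vector becomes divisible by $p^{k}$ after multiplication by any $a$ with $v(a)>1/(p-1)$. Applying it to our regular function, we get
\[
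v(\partial_{i}f)\geq k-\frac{1}{p-1}.
\]
The operators $\partial^{[\beta]}$ are $O$-linear and $\pi$ is a uniformizer of $R$, so they do not decrease valuations. From \eqref{hasse} we conclude that
\[
v(\alpha_{i})+v(\partial^{[\alpha]}f)\geq k-\frac{1}{p-1}\qquad(\alpha_{i}\geq 1).
\]
If $1\leq\alpha_{i}<q$, then $v(\alpha_{i})<k-1/(p-1)$ by the choice of $q$, and hence $\partial^{[\alpha]}f\in\pi R$. The reduction $\overline\Phi:\kappa\to\kappa[[u]]$ therefore satisfies
\[
\overline\Phi(\bar f)\equiv\bar f\pmod{(u_{1}^{q},\dots,u_{d}^{q})}.
\]
The same congruence holds for every element of $\kappa^{q}$. Write $\bar f=P(\bar t)$, where $P$ is a polynomial over $\kappa^{q}$ of degree less than $q$ in each variable. Then $P(\bar t+u)\equiv P(\bar t)$ modulo $(u_{1}^{q},\dots,u_{d}^{q})$. Because of the degree bound this is an equality of polynomials. So $P$ is constant, and $\bar f\in\kappa^{q}$.
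\end{proof}

\section{Subvarieties of Siegel modular varieties}\label{degrees}

We compute the degree of a subvariety on its reduction modulo a prime dividing the level. Proposition \ref{key} then applies to every component of the reduction.

\begin{thm}\label{divisible}
Let $N\geq 3$, and let $Z\subset\A^{*}_{g}(N)_{\C}$ be an irreducible closed subvariety of dimension $d\geq 1$.
\begin{itemize}
\item[(a)] Assume that $N$ is the product of two coprime integers, both at least $3$. Then $\lam^{d}\cdot Z$ is divisible by $N^{d}$ if $N$ is odd, and by $(N/2)^{d}$ if $N$ is even.
\item[(b)] For every $N\geq 3$, the integer $2^{d}\,|\Sp_{2g}(\Z/12)|\,(\lam^{d}\cdot Z)$ is divisible by $N^{d}$.
\end{itemize}
\end{thm}

\begin{proof}
We start with (a). By (S2), after lowering $g$ we may assume that the generic point of $Z$ lies in $\A_{g}(N)$. Let $p$ be a prime dividing $N$, and write $N=p^{k}M$ with $p\nmid M$. The hypothesis gives $M\geq 3$. With $q$ as in Section \ref{local}, we have to show that $q^{d}$ divides $\lam^{d}\cdot Z$.

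The variety $Z$ is defined over a finitely generated field containing $\zeta_{N}$, and any such field embeds in a finite extension of $\Q_{p}$. We may thus regard $Z$ as a geometrically integral variety over the fraction field $L$ of a ring $O$ as in Section \ref{local}. Take the closure of the image of $Z$ in $\A^{*}_{g}(M)_{O}$, and let $\mathcal Z$ be its normalization in the function field $L(Z)$. It is flat and projective over $O$, and its generic fiber is the normalization of $Z$. By the reduced fiber theorem \cite[Tag 09IL]{Stacks}, after replacing $L$ by a finite extension, $\mathcal Z$ is smooth over $O$ at the generic points of its special fiber. Flatness then gives
\[
\lam^{d}\cdot Z=\sum_{W}\lam^{d}\cdot W,
\]
where $W$ runs over the irreducible components of the special fiber.

Fix $W$, with function field $\kappa$, and let $R$ be the completed local ring of $\mathcal Z$ at its generic point. By smoothness, $\pi$ is a uniformizer of $R$. The fraction field of $R$ contains $L(Z)$, so it carries a principally polarized abelian variety with a level $N$ structure. Let $B$ be the abelian scheme over $R$ given by (S3), and let $h$ be its dimension. The Galois action on its $N$-torsion is trivial. Choosing a symplectic basis of $B[M]$, we get a point $x\in\A_{h}(M)(R)$. By Proposition \ref{key}, the reduction $\bar x$ is defined over $\kappa^{q}$.

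Again by (S3), the map $W\to\A^{*}_{g}(M)_{\overline{\F}_{p}}$ sends $\Spec\kappa$ to a $\kappa$-point $y$ of a stratum $\A_{h}(M)$. Over $\overline\kappa$, the points $y$ and $\bar x$ have the same underlying polarized abelian variety. They therefore differ by an element of $\Sp_{2h}(\Z/M)$, and $y$ is also defined over $\kappa^{q}$. In other words, the function field of the image $W'$ of $W$ is contained in $\kappa^{q}$.

If $\dim W'<d$, then $\lam^{d}\cdot W=0$. Otherwise the degree of $W\to W'$ is a multiple of $[\kappa:\kappa^{q}]=q^{d}$. Since $\lam$ is a line bundle on $\A^{*}_{g}(M)$, the number $\lam^{d}\cdot W'$ is an integer. In both cases $q^{d}$ divides $\lam^{d}\cdot W$, which proves (a).

For (b), observe that $N'=\mathrm{lcm}(N,12)$ satisfies the hypothesis of (a). The variety $\A^{*}_{g}(N)_{\C}$ is the quotient of $\A^{*}_{g}(N')_{\C}$ by a subgroup of $\Sp_{2g}(\Z/12)$. So the degree over $Z$ of a component of its preimage divides $|\Sp_{2g}(\Z/12)|$. We conclude by applying (a) to this component.
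\end{proof}

For $g=1$ the degree of $\lam$ is $|\mathrm{SL}_{2}(\Z/N)|/24$. If $N$ is squarefree with largest prime factor $p>3$, this is not divisible by $p^{2}$. So for curves, $N$ cannot be replaced by a higher power of $N$.

The theorem applies to any family of principally polarized abelian varieties with a level structure. For Jacobians it restricts the topology of Kodaira fibrations.

\begin{cor}
Let $S\to C$ be a smooth fibration of a complex projective surface over a curve, with connected fibers of genus $g\geq 2$. Let $N>1$ be odd and not a prime power. If the monodromy acts trivially on the homology of the fiber modulo $N$, then the signature of $S$ is divisible by $4N$.
\end{cor}

\begin{proof}
The Jacobians of the fibers define a map $C\to\A_{g}(N)_{\C}$, and the signature of $S$ is four times the degree of $\lam$ on $C$.
\end{proof}

\section{Homology classes of small degree}\label{small}

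Next we show that the congruence has no topological explanation. The idea is that modulo a prime $\ell\nmid N$ there are complete families of mutually isogenous abelian varieties, and that these lift to every level prime to $\ell$. We write $\breve{\Z}_{\ell}$ for the Witt vectors of $\overline{\F}_{\ell}$, with a chosen embedding in $\C$.

\begin{lem}\label{specialize}
Let $\mathcal Y$ be the complement of a relative normal crossings divisor in a smooth projective $\breve{\Z}_{\ell}$-scheme, with complex fiber $Y$, and let $\lam$ be a line bundle on $\mathcal Y$. Let $S$ be a projective variety of dimension $d$ over $\overline{\F}_{\ell}$ with a map to the special fiber, such that $e=\lam^{d}\cdot S\neq 0$. Then there is $\alpha\in H_{2d}(Y;\Z)$ with $\lam^{d}\cdot\alpha=e\ell^{j}$ for some $j\geq 0$.
\end{lem}

\begin{proof}
Write $\lam^{d}\cdot H_{2d}(Y;\Z)=a\Z$. Then $c_{1}(\lam)^{d}$ is divisible by $a$ in $H^{2d}(Y;\Z)$ modulo torsion. Let $p\neq\ell$ be a prime. Under our hypothesis on $\mathcal Y$, specialization is an isomorphism
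\[
H^{*}(\mathcal Y_{\overline{\F}_{\ell}};\Z_{p})\cong H^{*}(Y;\Z_{p}),
\]
compatible with Chern classes \cite[Th.\ finitude, Appendice]{SGA45}. Evaluating on $S$ gives $e\in a\Z_{p}$. As this holds for all $p\neq\ell$, the integer $a$ divides $e\ell^{j}$ for some $j$.
\end{proof}

For the rest of this section, $X(N)$ is a congruence tower of dimension $n\geq 2$. We take $d=1$, except that when $\D^{+}$ is a ball we allow any $d$ with $1\leq d\leq n/2$. Consider the ideal of degrees
\[
I_{d}(N)=\lam^{d}\cdot H_{2d}(X(N);\Z)\subset\Z.
\]
If $N$ divides $N'$, push-forward and transfer of homology classes give
\begin{equation}\label{transfer}
[\Gamma(N):\Gamma(N')]\,I_{d}(N)\subset I_{d}(N')\subset I_{d}(N).
\end{equation}

\begin{prop}\label{basic}
For infinitely many primes $\ell$ there is an integer $e_{\ell}>0$ with the following property. For every $N\geq 3$ prime to $\ell$, the ideal $I_{d}(N)$ contains $e_{\ell}\ell^{j}$ for some $j\geq 0$.
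\end{prop}

\begin{proof}
Let $U(N)\subset G(\mathbb A_{f})$ be the intersection of $G(\mathbb A_{f})$ with the level $N$ subgroup of $\GSp_{2g}(\widehat{\Z})$. Then $X(N)$ is a connected component of the Shimura variety of level $U(N)$. Let $\ell>3$ be so large that the closure of $G$ in $\GSp_{2g}$ over $\Z_{(\ell)}$ is reductive, and fix a place of $\overline{\Q}\subset\C$ over $\ell$. By \eqref{transfer}, it is enough to treat sufficiently divisible $N$ prime to $\ell$.

For such $N$ the Shimura variety has a smooth integral model $\mathcal S_{N}$ over $\breve{\Z}_{\ell}$, finite over a Siegel moduli scheme \cite[Theorem 2.3.8]{Kisin}. It is the complement of a relative normal crossings divisor in a smooth projective scheme \cite[Theorem 1]{Madapusi}. In particular, its special and complex fibers have the same connected components. The group $G(\mathbb A^{\ell}_{f})$ acts on the tower of the $\mathcal S_{N}$, and it acts transitively on the inverse limit of the sets of components \cite[Lemma 2.2.5]{Kisin}.

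The basic locus of the special fiber is not empty \cite[Theorem 1]{KMS}. By the uniformization theorem of Rapoport--Zink, Kim and Howard--Pappas \cite[Theorem A]{HP}, it is identified with
\[
G'(\Q)\backslash\big(\mathcal M\times G(\mathbb A^{\ell}_{f})/U(N)^{\ell}\big),
\]
compatibly with $N$ and with the action of $G(\mathbb A^{\ell}_{f})$. Here $G'$ is an inner form of $G$, and $\mathcal M$ is the reduced Rapoport--Zink space. The scheme $\mathcal M$ does not depend on $N$, and its irreducible components are projective \cite[Proposition 2.32]{RZ}. By \cite[Theorem 3.1 and \S 3.2]{Zhu}, its dimension is
\[
\dim\mathcal M=\frac{n-\mathrm{def}}{2},\qquad \mathrm{def}=\mathrm{rk}_{\Q_{\ell}}G-\mathrm{rk}_{\Q_{\ell}}G'.
\]

We claim that $\dim\mathcal M\geq d$ for infinitely many $\ell$, with a suitable place over $\ell$. Write $G^{\mathrm{ad}}=\mathrm{Res}_{F_{0}/\Q}G_{0}$, with $F_{0}$ totally real and $G_{0}$ absolutely simple of absolute rank $r$. Let $m$ be the number of real embeddings of $F_{0}$ at which $G_{0}$ is not compact. Each of the $m$ irreducible factors of $\D^{+}$ has dimension at least $r$, with equality only for the ball. The $\Q_{\ell}$-simple factors of $G^{\mathrm{ad}}$ correspond to the orbits of Frobenius on the embeddings of $F_{0}$. If an orbit consists of compact embeddings, the Hodge cocharacter is trivial on that factor, and the factor is unchanged in $G'$. Every other orbit contributes at most $r$ to the defect. There are three cases.

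If $m=1$ and $\D^{+}$ is not a ball, then $\mathrm{def}\leq r<n$ for every $\ell$.

If $m\geq 2$, we use Chebotarev's theorem to choose the place so that Frobenius sends one non-compact embedding to another. Then $\mathrm{def}\leq(m-1)r<n$.

If $\D^{+}$ is a ball, we choose the place so that Frobenius is complex conjugation in a Galois splitting field of $G$. Since $n\geq 2$, the only contributing factor is then a quasi-split unitary group in $n+1$ variables over $\Q_{\ell}$. Its inner forms are unitary groups of hermitian spaces, and an anisotropic hermitian space over an $\ell$-adic field has dimension at most two. So $\mathrm{def}\leq 1$, and $\dim\mathcal M=\lfloor n/2\rfloor$. The claim follows in all three cases.

Choose a projective subvariety $S\subset\mathcal M$ of dimension $d$. For each $\gamma\in G(\mathbb A^{\ell}_{f})$, the uniformization gives a compatible system of finite maps from $S\times\{\gamma\}$ to the special fibers of the $\mathcal S_{N}$. By transitivity, we can choose $\gamma$ so that for every $N$ the image lies in the component of $\mathcal S_{N}$ with complex fiber $X(N)$. The number $e_{\ell}=\lam^{d}\cdot S$ is independent of $N$, and it is positive because $\lam$ is ample. Lemma \ref{specialize} finishes the proof.
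\end{proof}

\begin{thm}\label{bounded}
There is an integer $b>0$ such that, for every $N\geq 3$, some class $\alpha\in H_{2d}(X(N);\Z)$ has $\lam^{d}\cdot\alpha=b$. For the Siegel tower of genus $g\geq 2$ and $d=1$, one can take $b=2$.
\end{thm}

\begin{proof}
Take two distinct primes $\ell_{1},\ell_{2}>3$ as in Proposition \ref{basic}, and set
\[
b=\prod_{i=1,2}e_{\ell_{i}}\,|\Sp_{2g}(\F_{\ell_{i}})|.
\]
Write $3N=\ell_{i}^{s}N'$ with $\ell_{i}\nmid N'$, so that $N'\geq 3$. The index of $\Gamma(3N)$ in $\Gamma(N')$ divides $|\Sp_{2g}(\F_{\ell_{i}})|$ times a power of $\ell_{i}$. By Proposition \ref{basic} and \eqref{transfer}, the ideal $I_{d}(N)$ contains $b\ell_{i}^{j_{i}}$ for some $j_{i}$. This holds for $i=1,2$, so it contains $b$.

For the Siegel tower we use the pencils of Moret-Bailly \cite{MB}. For each odd prime $\ell$, he constructs a principally polarized abelian surface over $\mathbb P^{1}_{\overline{\F}_{\ell}}$ whose Hodge bundle has degree $\ell-1$. Take its product with a constant principally polarized abelian variety of dimension $g-2$. As $\mathbb P^{1}$ is simply connected, this gives a map to $\A_{g}(N)$ whenever $\ell\nmid N$. The toroidal compactifications of \cite{FC} allow us to apply Lemma \ref{specialize}. So a generator of $I_{1}(N)$ divides $\ell-1$ times a power of $\ell$, for every odd $\ell\nmid N$. Taking $\ell\equiv-1\pmod{4p}$ shows that this generator is divisible neither by $4$ nor by any odd prime $p$.
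\end{proof}

\section{The integral Hodge conjecture for Shimura varieties}\label{final}

It remains to see that the classes of Theorem \ref{bounded} are Hodge classes. For ball quotients we have (B1) and (B2). In higher rank we use a standard vanishing result, whose proof we recall.

\begin{prop}\label{vanishing}
In a congruence tower of rank at least three, $h^{2,0}(\overline X(N))=0$ for all $N$.
\end{prop}

\begin{proof}
By birational invariance we may take $\overline X(N)$ to be a smooth toroidal compactification. The invariant K\"ahler form $\omega$ has Poincar\'e growth along the boundary \cite{Mumford}. If $\psi$ is a holomorphic $2$-form on $\overline X(N)$, then $\psi\wedge\overline\psi\wedge\omega^{n-2}$ is integrable. So $\psi$ is a square integrable harmonic form on $X(N)$.

By \cite{BG}, such forms come from the relative Lie algebra cohomology of the discrete spectrum of $\Gamma(N)$ in the connected automorphism group of $\D^{+}$. The lattice $\Gamma(N)$ is irreducible, so a nontrivial representation in this spectrum is nontrivial on every simple factor. A nontrivial irreducible unitary representation of a simple factor has no cohomology below the real rank of that factor \cite[V.3]{BW}. By the K\"unneth formula, only the trivial representation contributes in degree two. Hence $\psi$ lifts to an invariant form on $\D^{+}$. Invariant $2$-forms have type $(1,1)$, so $\psi=0$.
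\end{proof}

\begin{thm}\label{main}
Let $X(N)$ be a congruence tower of dimension $n$. Assume one of the following:
\begin{itemize}
\item[(a)] the rank is at least three, and $d=1$;
\item[(b)] the tower consists of ball quotients of the second type, $n+1$ is prime, and $1\leq d<n/2$;
\item[(c)] the tower is the one in \textup{(B2)}, $N$ is prime to $q_{0}$, and $1\leq d<n/2$.
\end{itemize}
Then there is an integer $c>0$, independent of $N$, such that $\Delta_{d}(\overline X(N))$ surjects onto a cyclic group of order
\[
\frac{N^{d}}{\gcd(N^{d},c)}.
\]
In particular, the integral Hodge conjecture for cycles of dimension $d$ fails on $\overline X(N)$, even modulo torsion, for all but finitely many such $N$.
\end{thm}

\begin{proof}
Every class in $H_{2d}(\overline X(N);\Z)$ is a Hodge class. In case (a) this follows from Proposition \ref{vanishing} and Serre duality. In cases (b) and (c), the group $H^{2n-2d}(X(N);\Q)$ is spanned by $\lam^{n-d}$, by (B1), (B2) and Poincar\'e duality.

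Consider the degree homomorphism
\[
\mathrm{Hdg}_{d}(\overline X(N))\to\Z,\qquad \alpha\mapsto\lam^{d}\cdot\alpha.
\]
By Theorem \ref{bounded}, its image is $a\Z$ for a positive divisor $a$ of $b$. Write $am\Z$ for the image of $\mathrm{Alg}_{d}(\overline X(N))$, so that $\Delta_{d}(\overline X(N))$ surjects onto $\Z/m$.

The degree of a $d$-dimensional subvariety of $\overline X(N)$ is either zero or a multiple of the degree of its image in $\A^{*}_{g}(N)_{\C}$. By Theorem \ref{divisible}(b), $N^{d}$ therefore divides $2^{d}\,|\Sp_{2g}(\Z/12)|\,am$. With
\[
c=2^{d}\,|\Sp_{2g}(\Z/12)|\,b,
\]
we find that $N^{d}$ divides $cm$. Hence $N^{d}/\gcd(N^{d},c)$ divides $m$.
\end{proof}

Case (b) provides counterexamples among the finite \'etale covers of the fake projective $4$-spaces constructed in \cite{PY}. Case (a) does the same for any torsion free irreducible lattice $\Gamma$ of abelian type and rank at least three. Indeed, for a commensurable tower the index of $\Gamma\cap\Gamma(N)$ in $\Gamma(N)$ is bounded, so the proof applies to these subgroups after a transfer.

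The varieties $\overline X(N)$ can be chosen to be defined over number fields, and each of our classes has an algebraic multiple. So they also violate the $p$-adic integral Tate conjecture over $\overline{\Q}$, for every prime $p$ dividing $N^{d}/\gcd(N^{d},c)$.

For Siegel modular varieties the constants are explicit and do not depend on the genus.

\begin{cor}\label{explicit}
Let $g\geq 3$, and let $N$ be the product of two coprime integers, both at least $3$. For $X(N)=\A_{g}(N)_{\C}$, the group $\Delta_{1}(\overline X(N))$ surjects onto a cyclic group of order $N/\gcd(N,4)\geq 3$.
\end{cor}

\begin{proof}
The tower has rank $g$. Repeat the proof of Theorem \ref{main} with $b=2$, using part (a) of Theorem \ref{divisible}.
\end{proof}

We end by returning to ball quotients. Without any assumption on Hodge numbers, the Toledo invariant separates holomorphic curves from arbitrary surfaces.

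\begin{cor}\label{toledo}
Let $X(N)$ be a congruence tower of compact ball quotients of dimension $n\geq 2$. There are positive rational numbers $t_{1}$ and $t_{2}$ such that for every $N$:
\begin{itemize}
\item[(a)] every holomorphic map from a compact Riemann surface to $X(N)$ has Toledo invariant in $Nt_{1}\Z$;
\item[(b)] some smooth map from a closed oriented surface to $X(N)$ has Toledo invariant $t_{2}$.
\end{itemize}
\end{cor}

\begin{proof}
By Section \ref{balls}, the Toledo invariant is $2\nu/(n+1)$ times the degree of $\lam$. So (a) follows from Theorem \ref{divisible}(b). Every class in $H_{2}(X(N);\Z)$ is represented by a map from a closed oriented surface, so (b) follows from Theorem \ref{bounded}.
\end{proof}

Finally, Theorem \ref{bounded} lets us run the argument of \cite{DiCerbo} in a whole congruence tower of surfaces. It gives the exact order of growth of the Seshadri constants $\epsilon(K_{X},x)=\inf_{C\ni x}(K_{X}\cdot C)/\mathrm{mult}_{x}C$, uniformly in the point and without the injectivity radius used in \cite{HT}.

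\begin{cor}\label{seshadri}
Consider a congruence tower of ball quotient surfaces of the second type. There is an integer $b'>0$ such that, for $X=X(N)$, every irreducible curve $C\subset X$ and every point $x\in X$,
\[
K_{X}\cdot C\geq\frac{K_{X}^{2}}{b'},\qquad \frac{2}{b'+2}\sqrt{K_{X}^{2}}\leq\epsilon(K_{X},x)\leq\sqrt{K_{X}^{2}}.
\]
\end{cor}

\begin{proof}
Let $\alpha$ be the class given by Theorem \ref{bounded}, and put $b'=K_{X}\cdot\alpha=\nu b$. By (B3), $C$ is numerically equivalent to $wK_{X}$ for some rational $w>0$. Since $C\cdot\alpha=wb'$ is an integer, $w\geq 1/b'$. This is the first inequality.

Set $\delta=K_{X}\cdot C$ and $m=\mathrm{mult}_{x}C$. By Toledo's inequality, in the form of \cite[Proposition 2.1]{DiCerbo}, the normalization $\overline C$ satisfies $2g(\overline C)-2\geq 2\delta/3$. Adjunction then gives
\[
m(m-1)\leq C^{2}+\frac{\delta}{3}\leq\Big(1+\frac{b'}{3}\Big)\frac{\delta^{2}}{K_{X}^{2}}.
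\]
Hence $m\leq 1+(1+b'/6)\,\delta/\sqrt{K_{X}^{2}}$. As $K_{X}^{2}\geq 9$, we also have $1\leq b'\delta/K_{X}^{2}\leq(b'/3)\,\delta/\sqrt{K_{X}^{2}}$. Together these give $m\leq(1+b'/2)\,\delta/\sqrt{K_{X}^{2}}$, which is the lower bound for $\epsilon(K_{X},x)$. The upper bound holds for any ample line bundle on a surface.
\end{proof}

\begin{thebibliography}{EGFS25}

\bibitem[AH62]{AH} M. F. Atiyah, F. Hirzebruch, Analytic cycles on complex manifolds. \textit{Topology} \textbf{1} (1962), 25--45.

\bibitem[BO20]{BO} O. Benoist, J. C. Ottem, Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero. \textit{Comment. Math. Helv.} \textbf{95} (2020), 27--35.

\bibitem[BR00]{BR} D. Blasius, J. Rogawski, Cohomology of congruence subgroups of $SU(2,1)^{p}$ and Hodge cycles on some special complex hyperbolic surfaces. \textit{Regulators in analysis, geometry and number theory}, 1--15, Progr. Math., 171, \textit{Birkh\"auser}, 2000.

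\bibitem[BG83]{BG} A. Borel, H. Garland, Laplacian and the discrete spectrum of an arithmetic group. \textit{Amer. J. Math.} \textbf{105} (1983), 309--335.

\bibitem[BW00]{BW} A. Borel, N. Wallach, Continuous cohomology, discrete subgroups, and representations of reductive groups. Second edition. \textit{Amer. Math. Soc.}, 2000.

\bibitem[Bru20]{Brunebarbe} Y. Brunebarbe, Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures. arXiv:2007.12965.

\bibitem[Clo93]{Clozel} L. Clozel, On the cohomology of Kottwitz's arithmetic varieties. \textit{Duke Math. J.} \textbf{72} (1993), 757--795.

\bibitem[Del78]{Deligne78} P. Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques. \textit{C. R. Acad. Sci. Paris} \textbf{287} (1978), A203--A208.

\bibitem[Del79]{Deligne79} P. Deligne, Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques. \textit{Proc. Sympos. Pure Math.} \textbf{33} (1979), Part 2, 247--289.

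\bibitem[DiC17]{DiCerbo} L. F. Di Cerbo, The Toledo invariant, and Seshadri constants of fake projective planes. \textit{J. Math. Soc. Japan} \textbf{69} (2017), 1601--1610.

\bibitem[EGFS25]{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties. arXiv:2507.15704.

\bibitem[FC90]{FC} G. Faltings, C.-L. Chai, Degeneration of abelian varieties. \textit{Springer-Verlag}, 1990.

\bibitem[FKW21]{FKW} B. Farb, M. Kisin, J. Wolfson, The essential dimension of congruence covers. \textit{Compos. Math.} \textbf{157} (2021), 2407--2432.

\bibitem[Far11]{Fargues} L. Fargues, La filtration canonique des points de torsion des groupes $p$-divisibles. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{44} (2011), 905--961.

\bibitem[Hil21]{Hill} R. M. Hill, Fractional weight multiplier systems on $SU(d,1)$. arXiv:2108.04538.

\bibitem[HP17]{HP} B. Howard, G. Pappas, Rapoport--Zink spaces for spinor groups. \textit{Compos. Math.} \textbf{153} (2017), 1050--1118.

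\bibitem[HT99]{HT} J.-M. Hwang, W.-K. To, On Seshadri constants of canonical bundles of compact complex hyperbolic spaces. \textit{Compositio Math.} \textbf{118} (1999), 203--215.

\bibitem[KM85]{KM} N. Katz, B. Mazur, Arithmetic moduli of elliptic curves. \textit{Princeton University Press}, 1985.

\bibitem[Kis10]{Kisin} M. Kisin, Integral models for Shimura varieties of abelian type. \textit{J. Amer. Math. Soc.} \textbf{23} (2010), 967--1012.

\bibitem[KMS22]{KMS} M. Kisin, K. Madapusi Pera, S. W. Shin, Honda--Tate theory for Shimura varieties. \textit{Duke Math. J.} \textbf{171} (2022), 1559--1614.

\bibitem[Kol92]{Kollar} J. Koll\'ar, Trento examples. \textit{Classification of irregular varieties (Trento, 1990)}, Lecture Notes in Math., 1515, \textit{Springer}, 1992.

\bibitem[Lan13]{Lan} K.-W. Lan, Arithmetic compactifications of PEL-type Shimura varieties. \textit{Princeton University Press}, 2013.

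\bibitem[Mad19]{Madapusi} K. Madapusi Pera, Toroidal compactifications of integral models of Shimura varieties of Hodge type. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{52} (2019), 393--514.

\bibitem[MB81]{MB} L. Moret-Bailly, Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb P^{1}$, I and II. \textit{Ast\'erisque} \textbf{86} (1981), 109--140.

\bibitem[Mum77]{Mumford} D. Mumford, Hirzebruch's proportionality theorem in the non-compact case. \textit{Invent. Math.} \textbf{42} (1977), 239--272.

\bibitem[PY09]{PY} G. Prasad, S.-K. Yeung, Arithmetic fake projective spaces and arithmetic fake Grassmannians. \textit{Amer. J. Math.} \textbf{131} (2009), 379--407.

\bibitem[RZ96]{RZ} M. Rapoport, Th. Zink, Period spaces for $p$-divisible groups. \textit{Princeton University Press}, 1996.

\bibitem[SS91]{SS} P. Schneider, U. Stuhler, The cohomology of $p$-adic symmetric spaces. \textit{Invent. Math.} \textbf{105} (1991), 47--122.

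\bibitem[Sch15]{Scholze} P. Scholze, On torsion in the cohomology of locally symmetric varieties. \textit{Ann. of Math.} \textbf{182} (2015), 945--1066.

\bibitem[SGA4h]{SGA45} P. Deligne et al., Cohomologie \'etale (SGA $4\frac12$). Lecture Notes in Math., 569, \textit{Springer}, 1977.

\bibitem[SGA7]{SGA7} A. Grothendieck et al., Groupes de monodromie en g\'eom\'etrie alg\'ebrique, I. Lecture Notes in Math., 288, \textit{Springer}, 1972.

\bibitem[Sta]{Stacks} The Stacks Project Authors, The Stacks Project.

\bibitem[ST21]{ST} M. Stover, D. Toledo, Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties. arXiv:2108.12404.

\bibitem[Tol89]{Toledo} D. Toledo, Representations of surface groups in complex hyperbolic space. \textit{J. Differential Geom.} \textbf{29} (1989), 125--133.

\bibitem[Tot13]{Totaro} B. Totaro, On the integral Hodge and Tate conjectures over a number field. \textit{Forum Math. Sigma} \textbf{1} (2013), e4.

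\bibitem[Zhu17]{Zhu} X. Zhu, Affine Grassmannians and the geometric Satake in mixed characteristic. \textit{Ann. of Math.} \textbf{185} (2017), 403--492.

\end{thebibliography}
\end{document}
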